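\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Flat blow-up for the complex Ginzburg--Landau equation]{Flat blow-up for the complex Ginzburg--Landau equation: all parameters and all profiles}
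\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study blow-up for the complex Ginzburg--Landau equation
\[\pa_tu=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u-\alpha u\quad\text{in }\R^N.\]
Duong, Nouaili and Zaag constructed flat blow-up solutions when $N=1$ and $\beta=0$. We remove both restrictions. For all values of the parameters, every nonnegative homogeneous polynomial of degree $2k\ge4$, degenerate or not, gives the profile of a solution which blows up at exactly one point.

In the supercritical range $\delta^2+\beta\delta(p+1)>p$ we prove a converse: a singularity of ODE type has one of these profiles or is flat to infinite order. In that range, the data leading to such a singularity form a meagre set. This proves a conjecture of Popp et al.\ within the class of ODE-type singularities.
\end{abstract}

\maketitle

\section{Introduction}

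This paper is concerned with the complex Ginzburg--Landau equation
\begin{equation}\label{GL}
\pa_tu=(1+i\beta)\Delta u+(1+i\delta)|u|^{p-1}u-\alpha u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N,\C),
\end{equation}
where $N\ge1$, $p>1$ and $\alpha,\beta,\delta\in\R$. Its role as an amplitude equation in physics is reviewed in \cite{AK}. The problem is locally well posed in $L^\infty$. If the maximal time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. A point $x_0$ is a blow-up point if $u$ is unbounded near $(x_0,T)$. We write
\[
\tau=T-t,\qquad \nu=\frac{1+i\delta}{p-1},\qquad \flat=p-\delta^2-\beta\delta(p+1),\qquad f_P(\xi)=(p-1+P(\xi))^{-\nu}.
\]

We begin with the semilinear heat equation, where $\alpha=\beta=\delta=0$. For Sobolev subcritical $p$, the possible behaviors near a blow-up point were classified in \cite{FK,HV1,V1}. Either a quadratic profile appears at the scale $\sqrt{\tau|\log\tau|}$, or a \emph{flat} profile $f_P$ appears at the scale $\tau^{1/2k}$, where $P\ge0$ is a homogeneous polynomial of degree $2k\ge4$. In dimension one, the first behavior is generic \cite{HV2} and the flat ones were constructed in \cite{BK}. In higher dimensions $P$ may be \emph{degenerate}, that is, vanish away from the origin. Merle and Zaag \cite{MZ} obtained the first single-point blow-up with a degenerate flat profile, for $P$ a multiple of $x_1^2x_2^2$. They also list extensions to positive definite polynomials and to some families of products.

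For general $\beta$ and $\delta$ there is no energy and no maximum principle. Energy methods apply when $\beta=\delta$ \cite{CDW}, and nonconstant self-similar solutions are studied in \cite{PS,DF}. In the subcritical range $\flat>0$, solutions with a profile at the scale $\sqrt{\tau|\log\tau|}$ were constructed in \cite{Z,MaZ}, and their stability in every dimension is proved in \cite{CHNW}. The critical case $\flat=0$ is treated in \cite{NZ,DNZc}.

In the supercritical range $\flat<0$, Popp et al.\ \cite{P} conjectured that blow-up is suppressed. As reported in \cite{DNZ}, the conjecture has two forms:
\begin{itemize}
\item[(A)] for fixed $\beta$ and large $|\delta|$, no solution has a profile at the scale $\sqrt{\tau|\log\tau|}$;
\item[(B)] for $\beta=0$ and large $|\delta|$, generic data do not blow up.
\end{itemize}
Duong, Nouaili and Zaag \cite{DNZ} showed that blow-up does occur for special data. For $N=1$, $\beta=0$, $k\ge2$ and $b_0>0$, they found solutions satisfying
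\begin{equation}\label{old}
\big\|\tau^\nu u(\cdot,t)-f_{b^*\xi^{2k}}(\cdot/\tau^{1/2k})\big\|_{L^\infty}\le C\tau^{\frac{\gamma_0}2(1-\frac1k)}
\end{equation}
for some $b^*$ close to $b_0$ and some small $\gamma_0>0$. They left open the cases $N\ge2$ and $\beta\ne0$, and expected that constraints on $(\beta,\delta)$ might arise in the latter. Our first result shows that there are none.

\begin{theorem}[Existence]\label{T1}
Let $N\ge1$, $p>1$ and $\alpha,\beta,\delta\in\R$. Let $h$ be a real $C^\infty$ function such that, near the origin,
\begin{equation}\label{hyp}
C_0^{-1}|x|^L\le h(x)\le C_0|x|^4
\end{equation}
for some $C_0,L>0$. There are $r_0,T_0,\eta,C>0$ with the following property. For every $T\in(0,T_0)$ there is $u_0\in C_c^\infty(\R^N,\C)$ whose solution blows up at time $T$, at the origin and nowhere else. With $v=(p-1)\tau+h(x)$, this solution satisfies
\begin{equation}\label{main}
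|u-v^{-\nu}|\le C\big(1+v^{\eta-\frac1{p-1}}|\log v|\big)\ \text{ for }|x|\le r_0,\qquad |u|\le C\ \text{ for }|x|\ge r_0 .
\end{equation}
For $x\neq0$ the limit $u(x,T)$ exists, and $u(x,T)\sim h(x)^{-\nu}$ as $x\to0$. If $h$ is a positive definite homogeneous polynomial of degree $2k$, one can take $\eta=1-\frac1k$.
\end{theorem}

\begin{coro}[All flat profiles occur]\label{C1}
Let the parameters be arbitrary, and let $P\ge0$ be a nonzero homogeneous polynomial of degree $2k\ge4$. For every small $T$ there is a solution which blows up at time $T$, only at the origin, with
\[\tau^\nu u(\tau^{1/2k}\xi,t)\to f_P(\xi)\quad\text{locally uniformly as }t\to T.\]
If $P$ is positive definite, the solution can be chosen so that
\begin{equation}\label{rate}
\big\|\tau^\nu u(\cdot,t)-f_P(\cdot/\tau^{1/2k})\big\|_{L^\infty(\R^N)}\le C\big(\tau^{1-\frac1k}|\log\tau|+\tau^{\frac1{p-1}}\big).
\end{equation}
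\end{coro}

In the supercritical range this list of profiles is complete, within the following class.

\begin{definition}
A solution has a \emph{singularity of ODE type} at $(x_0,T)$ if
\[
\sup_{0\le t<T}\tau^{\frac1{p-1}}\|u(t)\|_{L^\infty}<\infty\quad\text{and}\quad \lim_{t\to T}((p-1)\tau)^{\frac1{p-1}}|u(x_0+y\sqrt\tau,t)|=1\ \text{ for all }y\in\R^N.
\]
\end{definition}

The singularities constructed in \cite{Z,MaZ,NZ,DNZc,CHNW,DNZ} and in Theorem \ref{T1} are all of ODE type.

\begin{theorem}[Classification]\label{T2}
Let $\flat<0$, and let $u$ have a singularity of ODE type at $(x_0,T)$. Then there is $\theta\in\R$ such that one of the following holds as $t\to T$, locally uniformly in $\xi$.
\begin{itemize}
\item[(a)] For some $k\ge2$ and some nonzero homogeneous polynomial $P\ge0$ of degree $2k$,
\[e^{-i\theta}\tau^\nu u(x_0+\tau^{1/2k}\xi,t)\to f_P(\xi).\]
\item[(b)] For every integer $d\ge3$, $\ e^{-i\theta}\tau^\nu u(x_0+\tau^{1/d}\xi,t)\to(p-1)^{-\nu}$.
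\end{itemize}
\end{theorem}

\begin{theorem}[Non-genericity]\label{T3}
Let $\flat<0$. Let $X$ be a Banach space which contains $C_c^\infty(\R^N,\C)$ and embeds continuously in $L^\infty(\R^N,\C)$. The set of $u_0\in X$ whose solution has a singularity of ODE type, at some point and some time, is meagre in $X$.
\end{theorem}

\begin{rem}[Comments on the results]
In contrast with \eqref{old}, estimate \eqref{rate} has an exactly prescribed profile and an explicit rate. Condition \eqref{hyp} holds for every real analytic $h\ge0$ with an isolated zero at the origin and $\nabla^2h(0)=0$, by the \L ojasiewicz inequality. To our knowledge, Theorem \ref{T1} and Corollary \ref{C1} are new in this generality even for the heat equation. In Theorem \ref{T2}, every profile in (a) occurs by Corollary \ref{C1}, and (b) occurs for plane waves $e^{ix_1}g(t)$.
\end{rem}

\begin{rem}[The conjecture]
For fixed $\beta$ and large $|\delta|$ we have $\flat<0$. A solution which converges in $L^\infty$ to a nonconstant profile $f_{b|\xi|^2}$ at the scale $\sqrt{\tau|\log\tau|}$, up to any time-dependent phase, is of ODE type. Theorem \ref{T2} excludes it. This proves (A) in the whole range $\flat<0$, and that range cannot be enlarged to any parameter with $\flat>0$, by \cite{MaZ,CHNW}.

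Theorem \ref{T3} proves (B) for singularities of ODE type. It also shows that flat solutions are unstable when $\flat<0$, as suspected in \cite{DNZ}. We do not prove (B) in full: other singularities, such as nonconstant self-similar ones, are not covered.
\end{rem}

\begin{rem}[Strategy of the proof]
For $\beta\ne0$ the linearized operator is neither self-adjoint nor diagonalizable. We avoid sharp estimates on it in two ways.
\begin{itemize}
\item We construct approximate solutions of arbitrarily high order, so that any fixed power of $\tau$ may be lost. Refining the ODE ansatz to beat such a loss is an idea of Cazenave, Martel and Zhao \cite{CMZ} and Cazenave, Han and Martel \cite{CHM}, for equations which can be solved backward in time. Our expansion in powers of $v$ and $\log v$ is of the Fuchsian kind used in \cite{KL}.
\item We dominate the linear flow by a real Ornstein--Uhlenbeck semigroup. The time-one map is then compact, and bounded potentials which tend to zero locally are small perturbations of it. The smoothing between Gaussian spaces behind this goes back, in blow-up problems, to \cite{HV1}.
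\end{itemize}
The proof of Theorem \ref{T2} also uses the splitting into neutral and stable regimes from \cite{FK,MZ98}, and the change of center from \cite{V2,MZ}.
\end{rem}

\noindent\textbf{Structure of the paper.} Section \ref{S2} introduces the similarity variables and the approximate solutions, and Section \ref{S3} states the linear estimates. Assuming these results, we prove the three theorems in Sections \ref{S4}, \ref{S5} and \ref{S6}. The technical proofs are in Sections \ref{S7} and \ref{S8}.

\section{Formulation of the problem}\label{S2}

We identify $\C$ with $\R^2$, and ``linear'' means $\R$-linear. Put
\[a=1+i\beta,\qquad c=1+i\delta,\qquad F(u)=c|u|^{p-1}u-\alpha u,\qquad\cE(u)=\pa_tu-a\Delta u-F(u).\]
The map $F$ is $C^1$. We fix $\chi\in C_c^\infty(\{|x|<2\})$ with $0\le\chi\le1$ and $\chi=1$ on $\{|x|\le1\}$.

\subsection{Similarity variables}
A spatially constant solution blowing up at time $T$ is
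\[\Omega(\tau)=e^{\alpha\tau}\Big((p-1)\int_0^\tau e^{(p-1)\alpha r}dr\Big)^{-\nu}.\]
The function $((p-1)\tau)^\nu\Omega(\tau)$ is smooth and equals $1$ at $\tau=0$. Set
\[y=(x-x_0)/\sqrt\tau,\qquad s=-\log\tau,\qquad w(y,s)=u(x,t)/\Omega(\tau).\]
Then $\tau\cE(u)/\Omega=R(w)$, where
\begin{equation}\label{eqw}
R(w)=\pa_sw-\cL_0w-\mu(s)G(w),\qquad \cL_0=a\Delta-\tfrac12y\cdot\nabla,\qquad G(w)=\nu(|w|^{p-1}-1)w,
\end{equation}
and $\mu=(p-1)\tau|\Omega|^{p-1}=1+O(e^{-s})$. For bounded $q$ we have $G(1+q)=Bq+G_2(q)+O(|q|^3)$, with
\begin{equation}\label{G2}
Bq=c\Re q,\qquad G_2(q)=c\Big(q\Re q+\tfrac12|q|^2+\tfrac{p-3}2(\Re q)^2\Big).
\end{equation}
The linearized operator is $\cL=\cL_0+B$. If $|w_1|,|w_2|\le M$ and $s\ge0$, then $D=w_1-w_2$ satisfies
\begin{equation}\label{diff}
|\pa_sD-\cL D|\le C_M\big(|w_1-1|+|w_2-1|+e^{-s}\big)|D|+|R(w_1)|+|R(w_2)|.
\end{equation}

\subsection{Approximate solutions}
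Let $h(x)$ and $\phi(x)$ be smooth and real, and let $v=(p-1)\tau+h$. For $n\ge1$, let $\cA_n$ be the complex span of the monomials
\begin{equation}\label{mono}
\alpha^j\prod_{i=1}^l\pa^{\gamma_i}h\ \prod_{i=1}^{l'}\pa^{\gamma_i'}\phi\ \ v^{n-l}(\log v)^r,\qquad 2j+\sum|\gamma_i|+\sum|\gamma_i'|=2n,
\end{equation}
where $j,l,l',r\ge0$ are integers and all the multi-indices are nonzero.

\begin{prop}\label{Papp}
There are $\psi_n\in\cA_n$, $n\ge1$, with coefficients depending only on $N,p,\beta,\delta$, such that
\[U_n=e^{i\phi}v^{-\nu}\exp(\psi_1+\dots+\psi_n)\]
has the following property. Let $0<\vartheta<\frac12$ and $\eta=1-2\vartheta$. On any set where
\begin{equation}\label{sym}
0<v\le\tfrac12,\qquad|\pa^\gamma h|\le C_\gamma v^{1-\vartheta|\gamma|},\qquad|\pa^\gamma\phi|\le C_\gamma\qquad\text{for all }|\gamma|\ge1,
\end{equation}
we have
\[|\psi_1+\dots+\psi_n|\le Cv^\eta|\log v|,\qquad|\nabla U_n|\le Cv^{-1/2}|U_n|,\qquad|\cE(U_n)|\le Cv^{n\eta-1}|U_n|.\]
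\end{prop}

The proof is given in Section \ref{S7}.

\section{Spectral properties of the linear operator}\label{S3}

Let $\rho$ be the probability measure proportional to $e^{-|y|^2/(4|a|^2)}dy$. We write $\langle f\rangle=\int f\,d\rho$, and $\|\cdot\|_r$ for the norm of $L^r(\rho)$. Let $\cH=L^2(\rho;\C)$, viewed as a real Hilbert space with norm $\|\cdot\|$. The Ornstein--Uhlenbeck semigroup is
\[\cM_Sf(y)=\int f\big(e^{-S/2}y+\sqrt{1-e^{-S}}\,y'\big)\,d\rho(y').\]
Nelson's hypercontractivity theorem \cite{N} states that
\begin{equation}\label{Nel}
\|\cM_Sf\|_{r_2}\le\|f\|_{r_1}\qquad\text{if }1<r_1\le r_2\le1+e^S(r_1-1).
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}\label{CS}
\cM_S|f|(y)\le C(R_0)\|f\|\qquad\text{if }S\ge1\text{ and }|y|\le R_0e^{S/2}.
\end{equation}
The next two lemmas are proved in Section \ref{S8}.

\begin{lemma}\label{Ldom}
Let $q$ be a mild solution in $\cH$ of $\pa_sq=\cL q+g$ for $s\ge\sigma$. Assume that $|g|\le V|q|+f$, with $0\le V\le\Lambda$ and $f\ge0$. There are constants $A,C$, depending only on $N,\beta,\delta,\Lambda$, such that
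\begin{equation}\label{dom}
|q(s)|\le Ce^{A(s-\sigma)}\cM_{s-\sigma}|q(\sigma)|+C\int_\sigma^se^{A(s-s')}\cM_{s-s'}f(s')\,ds'.
\end{equation}
Moreover, for $1\le S\le3$, with suprema taken over $[\sigma,\sigma+S]$,
\begin{equation}\label{pert}
\|q(\sigma+S)-e^{S\cL}q(\sigma)\|\le C\|q(\sigma)\|\sup\|V\|_8+C\sup\|f\|.
\end{equation}
\end{lemma}

Since $\|f\|_8\le\|f\|_\infty^{3/4}\|f\|^{1/4}$, the difference $D$ in \eqref{diff} satisfies, for $1\le S\le3$,
\begin{equation}\label{step}
\begin{split}
\|D(\sigma+S)-e^{S\cL}D(\sigma)\|\le{}& C\|D(\sigma)\|\sup\big(\|w_1-1\|^{1/4}+\|w_2-1\|^{1/4}+e^{-s}\big)\\
&+C\sup\big(\|R(w_1)\|+\|R(w_2)\|\big).
\end{split}
\end{equation}

\begin{lemma}\label{Lspec}
The operator $\cK=e^{\cL}$ is compact on $\cH$. Its nonzero eigenvalues are $e^{\lambda_j}$, where $\lambda_j=1-\frac j2$ and $j\ge0$. The corresponding generalized eigenspace $E_j$ consists of polynomials, and $\dim E_j=d_j+d_{j-2}$. Here $d_j$ is the dimension of the space of real homogeneous polynomials of degree $j$, and $d_{-1}=d_{-2}=0$.

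Let $\Pi_j$ be the spectral projection onto $E_j$. Then $E_0=\R c$ and $E_1=\{c\,e\cdot y:e\in\R^N\}$. The space $E_2$ consists of the functions
\begin{equation}\label{E2}
f=c\big(Q-(1-\beta\delta)\Delta Q\big)+i\omega,\qquad Q\text{ a real quadratic form},\ \omega\in\R,
\end{equation}
and for these $\cL f=i\beta(1+\delta^2)\Delta Q$.

Let $\cQ(f)$ be the quadratic part of $\Re\Pi_2f$. Then $\cQ\cL=0$. If $f$ is a polynomial of degree at most $2$, then $\cQ(f)$ is the quadratic part of $\Re f$.
\end{lemma}

For $\lambda\notin\{\lambda_j\}$ put $\Pi^+=\sum_{\lambda_j>\lambda}\Pi_j$ and $\Pi^-=1-\Pi^+$. Let $\ell_\lambda$ be the space of sequences $(g_m)_{m\ge0}$ in $\cH$ with $[g]_\lambda=\sup_me^{-\lambda m}\|g_m\|<\infty$. By Lemma \ref{Lspec} and the spectral radius formula, the Lyapunov--Perron operator
\[(\cT g)_m=\sum_{0\le l<m}\cK^{m-1-l}\Pi^-g_l-\sum_{l\ge m}\cK^{m-1-l}\Pi^+g_l\]
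is bounded on $\ell_\lambda$. For $g\in\ell_\lambda$, the solutions of $q_{m+1}=\cK q_m+g_m$ are
\begin{equation}\label{LP}
q_m=(\cT g)_m+\cK^mf,\qquad f\in\cH.
\end{equation}
Such a solution belongs to $\ell_\lambda$ if and only if $\Pi^+f=0$. In that case $f=\Pi^-q_0$ and $\Pi^+q_0=(\cT g)_0$.

\section{Proof of Theorem \ref{T1} assuming some technical results}\label{S4}

Here $x_0=0$, $\phi=0$ and $s_0=-\log T$. The constants do not depend on $T$.

\subsection{Choice of the approximate solution}
We may assume $L\ge6$. By \eqref{hyp}, $|\nabla^2h|\le C|x|^2$ near the origin. Since $h\ge0$, Taylor's formula gives $|\nabla h(x)|\le h(x)/r+Cr|x|^2$ for $0<r\le|x|$. Taking $r=\sqrt{h(x)/C_0}/|x|$, we get
\[|\nabla h|\le C|x|\sqrt h\le Ch^{\frac12+\frac1L},\qquad|\nabla^2h|\le Ch^{\frac2L}.\]
Hence \eqref{sym} holds for small $|x|$ and $\tau$ with $\vartheta=\frac12-\frac1L$. The conditions with $|\gamma|\ge3$ are automatic because $\vartheta\ge\frac13$. If $h$ is positive definite and homogeneous of degree $2k$, then \eqref{sym} holds with $\vartheta=\frac1{2k}$.

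We choose the parameters in the following order.
\begin{enumerate}
\item Let $\Lambda=|c|+6\sup_{|w|\le5}|G'(w)|$, and let $A$ be given by Lemma \ref{Ldom}.
\item Fix $K\ge L\big(A+2+\frac1{p-1}\big)$ with $2K\notin\mathbb Z$.
\item Fix $n$ with $n\eta-1-\frac1{p-1}\ge K$.
\item Take $r_0$ and $T_0$ so small that \eqref{hyp}, \eqref{sym} and $|\psi_1+\dots+\psi_n|\le1$ hold for $|x|\le2r_0$, $0<\tau\le T_0$.
\end{enumerate}
Set $U=\chi(x/r_0)U_n$ and $W=U/\Omega$. After decreasing $T_0$, we have $|W|\le4$, $|\Omega|\ge1$ and $\mu\le2$. Also $W(y,s)\to1$ as $s\to\infty$ for each $y$. Since $v$ is bounded below for $r_0\le|x|\le2r_0$, Proposition \ref{Papp} gives
\begin{equation}\label{err}
|U|^{p-1}\le C\min(\tau^{-1},|x|^{-L}),\qquad|\cE(U)|+|R(W)|\le C\min(1,\tau+|x|^2)^K.
\end{equation}
In particular $\|R(W)(s)\|\le Ce^{-Ks}$.

\subsection{A modified problem and preparation of initial data}
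Let $\pi$ be the nearest-point projection of $\C$ onto the closed unit disc. Consider
\begin{equation}\label{mod}
\pa_tz=a\Delta z+\mathcal N(z)-\cE(U),\qquad\mathcal N(z)=F(U+\pi z)-F(U)+F'(U)(z-\pi z).
\end{equation}
If $|z|\le1$, then $U+z$ solves \eqref{GL}. The map $\mathcal N$ vanishes at $0$ and is globally Lipschitz, with constant $C(1+|U|^{p-1})$.

Let $\pi_s$ be the projection onto the disc of radius $|\Omega|^{-1}$. In similarity variables, $q=z/\Omega$ solves
\begin{equation}\label{modq}
\pa_sq=\cL q+\mathcal G(q)-R(W),\qquad\mathcal G(q)=\mu\big[G(W+\pi_sq)-G(W)+G'(W)(q-\pi_sq)\big]-Bq.
\end{equation}
At the point $(y,s)$, the Lipschitz constant of $\mathcal G$ is at most
\[V=|\mu G'(W)-B|+\mu\sup_{|\zeta|\le1/|\Omega|}|G'(W+\zeta)-G'(W)|.\]
We have $V\le\Lambda$ and $V\to0$ pointwise as $s\to\infty$. Hence $\|V(s)\|_8\to0$.

\begin{prop}\label{Pinner}
For small $T$, equation \eqref{modq} has a solution on $[s_0,\infty)$ with
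\[q(s_0)\in C_c^\infty,\qquad\|q(s_0)\|_\infty\le Ce^{-Ks_0},\qquad\|q(s)\|\le Ce^{-Ks}.\]
\end{prop}

\begin{proof}
Since $\mathcal G$ is globally Lipschitz on $\cH$, equation \eqref{modq} defines maps $\Phi_m:\cH\to\cH$ from time $s_0+m$ to time $s_0+m+1$. By Lemma \ref{Ldom}, $\|\Phi_m(0)\|\le Ce^{-K(s_0+m)}$. By \eqref{pert} applied to the difference of two solutions, the Lipschitz constant of $\Phi_m-\cK$ tends to $0$ as $T\to0$, uniformly in $m$.

Take $\lambda=-K$. The projection $\Pi^+$ has finite rank and $C_c^\infty$ is dense in $\cH$. So there is a linear map $J:\operatorname{Ran}\Pi^+\to C_c^\infty$ with $\Pi^+J=1$. Put
\[(\widetilde\cT g)_m=(\cT g)_m+\cK^m(J-1)(\cT g)_0.\]
By \eqref{LP}, $\widetilde\cT$ is bounded on $\ell_{-K}$, and $\widetilde\cT g$ solves $q_{m+1}=\cK q_m+g_m$ with $q_0=J(\cT g)_0$.

For small $T$, the map $q\mapsto\widetilde\cT\big((\Phi_m(q_m)-\cK q_m)_m\big)$ is a contraction of $\ell_{-K}$. Its fixed point satisfies $q_{m+1}=\Phi_m(q_m)$ and $[q]_{-K}\le Ce^{-Ks_0}$. The datum $q_0$ lies in the fixed finite-dimensional space $\operatorname{Ran}J$, which gives the bound on $\|q_0\|_\infty$. Intermediate times are covered by \eqref{dom}.
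\end{proof}

\subsection{Removing the truncation}
The corresponding solution $z$ of \eqref{mod} has $z(0)\in C_c^\infty$ and $\|z(0)\|_{L^\infty}\le CT$. It is bounded on $[0,T']$ for each $T'<T$. We claim that
\begin{equation}\label{zin}
|z(x,t)|\le C\tau\qquad\text{whenever }|x|^{2L}\le\tau.
\end{equation}
For such a point, apply \eqref{dom} with $\sigma=\max(s_0,s/L)$ and $f=|R(W)|$.

If $\sigma=s/L$, then $|y|\le e^{(s-\sigma)/2}$, so \eqref{CS} gives $\cM_{s-\sigma}|q(\sigma)|(y)\le Ce^{-Ks/L}$. If $\sigma=s_0$, the same bound follows from the bound on $\|q(s_0)\|_\infty$. For $\sigma\le s'\le s$, \eqref{err} gives
\[\cM_{s-s'}f(s')(y)\le Ce^{-Ks'}\big(1+e^{-(s-s')}|y|^2\big)^K=C(e^{-s'}+|x|^2)^K\le Ce^{-Ks/L}.\]
Thus $|q(y,s)|\le Cs\,e^{(A-K/L)s}$, and \eqref{zin} follows from the choice of $K$.

By \eqref{err} and \eqref{zin}, we have $|\mathcal N(z)|\le C$ where $|x|^{2L}\le\tau$. Elsewhere $|U|^{p-1}\le C\tau^{-1/2}$, so $|\mathcal N(z)|\le C\tau^{-1/2}|z|$. Duhamel's formula for \eqref{mod} now gives
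\[\|z(t)\|_{L^\infty}\le CT+C\int_0^t(T-t')^{-1/2}\|z(t')\|_{L^\infty}\,dt'.\]
By Gronwall's lemma, $\|z(t)\|_{L^\infty}\le CT\le1$ on $[0,T)$ if $T$ is small.

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{T1}]
Since $|z|\le1$, the function $u=U+z$ solves \eqref{GL}, and $u(0)\in C_c^\infty$. Estimate \eqref{main} follows from Proposition \ref{Papp}, and it shows that the origin is the only blow-up point. The source term in \eqref{mod} belongs to $L^1(0,T;L^\infty)$, so $z(t)$ converges uniformly as $t\to T$. Hence $u(x,T)$ exists for $x\ne0$. Its behavior near the origin follows from \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
For the first statement take $h=P+|x|^{2k+2}$, and evaluate \eqref{main} at $x=\tau^{1/2k}\xi$. For the second take $h=P$, so that $f_P(x/\tau^{1/2k})=\tau^\nu v^{-\nu}$. Multiplying \eqref{main} by $\tau^{1/(p-1)}$ and using $v\ge(p-1)\tau$ gives \eqref{rate}.
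\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

In this section $\flat<0$ and $x_0=0$. By assumption $R(w)=0$, $|w|\le C_I$ for some $C_I\ge1$, and $|w(y,s)|\to1$ for each $y$.

\subsection{Exclusion of the neutral modes}

\begin{prop}\label{Pdecay}
There is $\theta_\infty\in\R$ such that $\|e^{-i\theta_\infty}w(s)-1\|\le Ce^{-s/4}$.
\end{prop}

\begin{proof}
\emph{Step 1: Modulation.} By dominated convergence, $\|G(w(s))\|\to0$. By \eqref{Mehler} below, $\|\nabla e^{S\cL_0}f\|_\infty\le Ce^{-S/2}\|f\|_\infty$ for $S\ge1$. Duhamel's formula on $[s-S,s]$ therefore gives $\limsup_{s\to\infty}\|w-\langle w\rangle\|\le Ce^{-S/2}$ for every $S\ge1$. So $w-\langle w\rangle\to0$ in $\cH$, and $|\langle w\rangle|\to1$.

For large $s$, let $\theta(s)$ be a $C^1$ argument of $\langle w(s)\rangle$, and put $q=e^{-i\theta}w-1$. Then $\|q\|\to0$, $\Im\langle q\rangle=0$, and
\begin{equation}\label{eqq}
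\pa_sq=\cL q+G_2(q)-i\theta'(1+q)+O(|q|^3+e^{-s}|q|).
\end{equation}
The functional $q\mapsto\langle\cL q\rangle$ is bounded on $\cH$, by integration by parts. Taking the imaginary part of the mean of \eqref{eqq}, we find
\begin{equation}\label{theta}
\theta'=\Im\langle\cL q\rangle+O(\|q\|^2+e^{-s}\|q\|)=O(\|q\|).
\end{equation}

Fix a large $\sigma$ and let $\tilde q=e^{-i\theta(\sigma)}w-1$. For $\sigma\le s\le\sigma+3$, \eqref{dom} gives $\|\tilde q(s)\|\le C\|q(\sigma)\|$. We also have $|\theta(s)-\theta(\sigma)|\le C\|\tilde q(s)\|$, hence
\[q=\tilde q-i(\theta(s)-\theta(\sigma))+O\big(\|\tilde q\|(\|\tilde q\|+|\tilde q|)\big).\]
Applying \eqref{step}, \eqref{dom} and \eqref{Nel} to $\tilde q$, we obtain for $1\le S\le3$
\begin{equation}\label{quot}
q(\sigma+S)=e^{S\cL}q(\sigma)+o(\|q(\sigma)\|)\ \text{ modulo }i\R,\qquad\|q(\sigma+2)\|_8\le C\|q(\sigma)\|.
\end{equation}

\emph{Step 2: A dichotomy.} Since $\cL i=0$, the semigroup acts on $\cH/i\R$. Since $q$ is orthogonal to $i$, its quotient norm is $\|q\|$. Split the quotient into the images of $E_0\oplus E_1$, of $E_2$, and of the remaining spectral subspace. By \eqref{E2}, the semigroup is the identity on the second piece. In suitable equivalent norms, the sizes $X_m,Y_m,Z_m$ of the three components of $q(m)$ therefore satisfy
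\[X_{m+1}\ge e^{1/3}X_m-o(\Sigma_m),\qquad|Y_{m+1}-Y_m|=o(\Sigma_m),\qquad Z_{m+1}\le e^{-1/3}Z_m+o(\Sigma_m),\]
where $\Sigma_m=X_m+Y_m+Z_m$. We may assume $\Sigma_m\ne0$ for all large $m$, since otherwise $q$ vanishes from some time on.

Let $\eps>0$. If $X_m\ge\eps(Y_m+Z_m)$ for one sufficiently large $m$, this inequality persists and $X_m$ grows geometrically, which is impossible. So $X_m=o(Y_m+Z_m)$. Next, if $Z_m\le Y_m/\eps$ for one sufficiently large $m$, this also persists, and
\[Z_{m+1}/Y_{m+1}\le e^{-1/4}Z_m/Y_m+o(1).\]
In that case $Z_m=o(Y_m)$. If this happens for no $\eps$, then $Y_m=o(Z_m)$, and $Z_{m+1}\le e^{-1/4}Z_m$ for large $m$.

In the last case $\|q(s)\|\le Ce^{-s/4}$, and the proposition follows by integrating \eqref{theta}. It remains to exclude the case $X_m+Z_m=o(Y_m)$, which we now assume.

Put $Q(s)=\cQ(q(s))$. Let $f_Q$ be the function \eqref{E2} with $\omega$ chosen so that $\Im\langle f_Q\rangle=0$. Since $Y_{m+1}/Y_m\to1$, \eqref{quot} and interpolation give
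\begin{equation}\label{neutral}
Q(s)\ne0,\qquad Q(s)\to0,\qquad e^{-s}=o(|Q(s)|),\qquad\|q(s)-f_{Q(s)}\|_6=o(|Q(s)|).
\end{equation}

\emph{Step 3: The equation for $Q$.} By \eqref{theta} and \eqref{neutral}, $\theta'=\beta(1+\delta^2)\Delta Q+o(|Q|)$. Applying $\cQ$ to \eqref{eqq} gives
\[Q'=\cQ\big(G_2(f_Q)\big)-\beta(1+\delta^2)\Delta Q\;\cQ(if_Q)+o(|Q|^2).\]
From \eqref{G2} one checks that $G_2(cQ)=c\big(\frac{p+\delta^2}2+i\delta\big)Q^2$, and then that
\[G_2(cQ)+\cL\Big(\frac{c(p+i\delta)}2Q^2\Big)=ac(p+i\delta)\big(Q\Delta Q+|\nabla Q|^2\big).\]
Note that $\Re[ac(p+i\delta)]=\flat$. The polynomials $G_2(f_Q)-G_2(cQ)$ and $if_Q$ have degree at most $2$. So Lemma \ref{Lspec} gives
\begin{gather*}
\cQ(G_2(cQ))=\flat\big(Q\Delta Q+|\nabla Q|^2\big),\qquad\cQ(if_Q)=-\delta Q,\\
\cQ\big(G_2(f_Q)-G_2(cQ)\big)=-(p-\delta^2)(1-\beta\delta)Q\Delta Q.
\end{gather*}
Since $\flat=(p-\delta^2)(1-\beta\delta)-\beta\delta(1+\delta^2)$, the terms in $Q\Delta Q$ cancel. Thus $Q'=\flat|\nabla Q|^2+o(|Q|^2)$, and for large $s$
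\begin{equation}\label{trace}
(\Delta Q)'=2\flat|\nabla^2Q|^2+o(|Q|^2)<0.
\end{equation}

\emph{Step 4: The sign of $Q$.} We claim that every limit point $Q_*$ of $Q(s)/|Q(s)|$ is nonpositive. Given the claim, $\Delta Q(s)<0$ for large $s$. By \eqref{trace}, $\Delta Q$ then cannot tend to $0$. This contradicts \eqref{neutral} and ends the proof.

Suppose that $s_l\to\infty$, $\eps_l=|Q(s_l)|$, $Q(s_l)/\eps_l\to Q_*$, and $\kappa=Q_*(y_0)>0$ for some $y_0$. For $\sigma\ge0$ and $\tau=e^{-s_l-\sigma}$, define
\[
w_l(y,\sigma)=e^{-i\theta(s_l)}w(y+e^{\sigma/2}y_0,s_l+\sigma),\qquad
\omega_l(\sigma)=\frac{\Omega\big(\tau-(p-1)\kappa\eps_le^{-s_l}\big)}{\Omega(\tau)}.
\]
Both are exact solutions in similarity variables, with $s=s_l+\sigma$. The first is $u$ seen from the center $e^{-s_l/2}y_0$, and $|w_l|\le C_I$. The second is constant in space and blows up earlier:
\[\omega_l(\sigma)=\big(1-(p-1)\kappa\eps_le^\sigma\big)^{-\nu}\big(1+O(\eps_le^{-s_l})\big).\]
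Let $\sigma_l$ be the first time at which $|\omega_l|=2C_I$. Then $\sigma_l\to\infty$, $\eps_le^{\sigma_l}\le C$, and $|\omega_l-1|\le C\eps_le^\sigma$ on $[0,\sigma_l]$.

Put $D_l=(w_l-\omega_l)/(\eps_le^\sigma)$. Translation by $y_0$ is bounded from $L^6(\rho)$ to $\cH$, so \eqref{neutral} gives
\[D_l(0)\to f_{Q_*}(\cdot+y_0)-\kappa c=f_{Q_*}+c\nabla Q_*(y_0)\cdot y\in E_1\oplus E_2.\]
By \eqref{dom} and \eqref{step}, for integers $0\le m\le\sigma_l-1$,
\[\|D_l(m+1)-e^{-1}\cK D_l(m)\|\le C\Big[\big(\eps_le^m(1+\|D_l(m)\|)\big)^{1/4}+e^{-s_l-m}\Big]\|D_l(m)\|.\]
For each fixed $m_0$ it follows that $\limsup_l\|D_l(m_0)\|\le Ce^{-m_0/2}$.

The powers of $e^{-1}\cK$ are bounded. As long as $\|D_l(m)\|\le1$, the sum over $m$ of the square brackets is bounded independently of $l$. The discrete Gronwall lemma then gives $\|D_l(m)\|\le C\|D_l(m_0)\|$ for $m\ge m_0$, with $C$ independent of $l$ and $m_0$. For $m_0$ and then $l$ large, this is less than $1$, so the bound holds for all $m_0\le m\le\sigma_l$. Since $m_0$ is arbitrary, \eqref{dom} gives $\|D_l(\sigma_l)\|\to0$. Hence $\|w_l(\sigma_l)-\omega_l(\sigma_l)\|\to0$. This is absurd, because $|w_l-\omega_l|\ge C_I$ at time $\sigma_l$.
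\end{proof}

After multiplying $u$ by a constant phase, we assume from now on that $\theta_\infty=0$.

\subsection{Expansion to arbitrary order}
Fix an integer $K\ge2$ and put $n=3K$. We call $(h,\phi)$ \emph{admissible} if $h$ and $\phi$ are real polynomials with $h=O(|x|^3)$ at the origin and $\phi(0)=0$. No sign is imposed on $h$. For large $s$ define
\[W_{h,\phi}=\chi(e^{-s/10}y)\,U_n/\Omega.\]

\begin{lemma}\label{Ljet}
Let $(h,\phi)$ be admissible.
\begin{itemize}
\item[(i)] For large $s$, we have $|W_{h,\phi}|\le2$, $\|W_{h,\phi}-1\|\le Ce^{-s/4}$ and $\|R(W_{h,\phi})\|\le Ce^{-Ks}$.
\item[(ii)] Let $j\ge3$, $\lambda_j>-K$ and $f\in E_j$. There are real homogeneous polynomials $h_*$ and $\phi_*$, of degrees $j$ and $j-2$, such that for large integers $m$
\[\|W_{h+h_*,\phi+\phi_*}(m)-W_{h,\phi}(m)-\cK^mf\|\le Ce^{(\lambda_j-1/4)m}.\]
\end{itemize}
\end{lemma}

The proof is given in Section \ref{S7}.

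\begin{prop}\label{Pexp}
There is an admissible pair $(h,\phi)$ such that $\|w(s)-W_{h,\phi}(s)\|\le Ce^{-(K-1)s}$ for large $s$.
\end{prop}

\begin{proof}
Suppose that $D=w-W_{h,\phi}$ satisfies $\|D(m)\|\le Ce^{\lambda m}$ for some $\lambda\in(1-K,-\frac14]$. By Proposition \ref{Pdecay}, this holds with $h=\phi=0$ and $\lambda=-\frac14$. By \eqref{step} and Lemma \ref{Ljet}(i),
\[\|D(m+1)-\cK D(m)\|\le Ce^{(\lambda-1/16)m}.\]
Choose $\lambda'\in[\lambda-\frac1{16},\lambda-\frac1{32}]$ different from all the $\lambda_j$. Apply \eqref{LP} with exponent $\lambda'$, starting from a large integer time. It gives $D(m)=\cK^mf+O(e^{\lambda'm})$, where $f$ is in the sum of the $E_j$ with $\lambda_j>\lambda'$.

The components of $f$ with $\lambda_j>\lambda$ vanish, because $D(m)=O(e^{\lambda m})$. So either $f=0$, or $f\in E_j$ for a single $j\ge3$ with $\lambda'<\lambda_j\le\lambda$. In the latter case we modify $(h,\phi)$ by Lemma \ref{Ljet}(ii). In both cases we obtain an admissible pair with $D(m)=O(e^{\lambda'm})$.

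After finitely many steps the exponent is at most $1-K$. Non-integer times are covered by \eqref{dom}.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{T2}]
Fix an integer $d_0\ge3$. Choose $\eps\in(0,p-1)$ with $((p-1)/\eps)^{1/(p-1)}>C_I$, and put $M=2(3(p-1)/\eps)^{1/(p-1)}$. Let $A$ be the exponent in \eqref{dom} for the inequality \eqref{diff} with this $M$. Choose $K$ with $2(K-1)/d_0>A+1$, and take $(h,\phi)$ from Proposition \ref{Pexp}. Let $d$ be the largest integer in $[3,d_0]$ with $h=O(|x|^d)$, and let $P$ be the part of $h$ of degree $d$.

For $R_0>0$, the compact set
\[\mathcal C=\{\xi:|\xi|\le R_0,\ p-1+P(\xi)\ge\eps\}\]
is star-shaped about the origin. Take $\tilde\chi\in C_c^\infty(\{p-1+P>\eps/2\})$ with values in $[0,1]$ and equal to $1$ on the $r$-neighborhood of $\mathcal C$, for some $r>0$. Put $\xi=x/\tau^{1/d}$ and $\widetilde W=\tilde\chi(\xi)U_n/\Omega$.

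On the support of $\widetilde W$ we have $v/\tau=p-1+P(\xi)+o(1)$, and \eqref{sym} holds with $\vartheta=\frac13$. So, for large $s$, we have $|\widetilde W|\le M$ and $|R(\widetilde W)|\le C$. Moreover $|R(\widetilde W)|\le Ce^{-Ks}$ where $\operatorname{dist}(\xi,\mathcal C)<r$. Since $\widetilde W=W_{h,\phi}$ for $|y|\le e^{s/10}$, the difference $D=w-\widetilde W$ satisfies $\|D(s)\|\le Ce^{-(K-1)s}$.

Let $\xi\in\mathcal C$ and $y=e^{s/2-s/d}\xi$. Apply \eqref{dom} with $\sigma=2s/d$. Since $|y|\le R_0e^{(s-\sigma)/2}$, \eqref{CS} gives
\[\cM_{s-\sigma}|D(\sigma)|(y)\le Ce^{-(K-1)\sigma}.\]
For $\sigma\le s'\le s$, the integral defining $\cM_{s-s'}|R(\widetilde W)(s')|(y)$ evaluates the residual at a point whose $\xi$-coordinate is within $e^{-s'/6}|y'|$ of $e^{-(s-s')/d}\xi$. This last point belongs to $\mathcal C$. So the integral is at most
\[Ce^{-Ks'}+C\rho\{|y'|\ge re^{s'/6}\}\le Ce^{-Ks'}.\]
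Hence $|D(y,s)|\le Cs\,e^{As-2(K-1)s/d}\to0$. We conclude that, uniformly for $\xi\in\mathcal C$,
\[w(e^{s/2-s/d}\xi,s)\to\Big(1+\frac{P(\xi)}{p-1}\Big)^{-\nu}.\]

If $P$ took a negative value, then for large $R_0$ the set $\mathcal C$ would contain a point with $p-1+P=\eps$. This would contradict $|w|\le C_I$. So $P\ge0$, and $\tau^\nu u(\tau^{1/d}\xi,t)\to f_P(\xi)$ locally uniformly on $\R^N$.

If $P\ne0$ for some $d_0$, then $d$ is even, so $d\ge4$ and (a) holds. Otherwise $d=d_0$ and $P=0$ for every $d_0$, which is (b).
\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S6}

For a datum $u_0$ and a parameter $\varpi=(T,x_0,\theta)\in\R^{N+2}$, put
\[q[u_0,\varpi](y,s)=e^{-i\theta}\,u(x_0+e^{-s/2}y,T-e^{-s})/\Omega(e^{-s})-1.\]
For an integer $M\ge1$, let $\mathcal Z_M$ be the set of pairs $(u_0,\varpi)$ such that $M^{-1}\le T\le M$, $|x_0|\le M$, $0\le\theta\le2\pi$, the solution exists on $[0,T)$, and
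\[\|q(s)\|_\infty\le M,\qquad\|q(s)\|\le Me^{-s/4}\qquad\text{for all }s>-\log T.\]
By continuous dependence on the data, $\mathcal Z_M$ is closed in $L^\infty\times\R^{N+2}$. Since $\varpi$ ranges over a compact set, the projection $\mathcal S_M$ of $\mathcal Z_M$ is closed in $L^\infty$. By Proposition \ref{Pdecay}, every datum leading to a singularity of ODE type belongs to some $\mathcal S_M$. So it suffices to show that each $u_0\in\mathcal S_M$ is a limit of data outside $\mathcal S_M$, along a finite-dimensional subspace of $C_c^\infty$.

\medskip
\emph{Step 1: A cone condition.} Take $\lambda=-\frac14$. Then $\Pi^+=\Pi_0+\Pi_1+\Pi_2$ has rank
\[n_+=N+2+\tfrac12N(N+1)>N+2.\]
Let $D$ be the difference of the functions $q$ attached to two elements of $\mathcal Z_M$. For $s_1>\log M$, the sequence $D_m=D(s_1+m)$ is in $\ell_\lambda$. By \eqref{step}, $g_m=D_{m+1}-\cK D_m$ satisfies $[g]_\lambda\le C_Me^{-s_1/16}[D]_\lambda$. By \eqref{LP},
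\[[D]_\lambda\le C\|D_0\|+C[g]_\lambda,\qquad\|\Pi^+D_0\|\le C[g]_\lambda.\]
We can therefore fix $s_1$, depending only on $M$, so that
\begin{equation}\label{cone}
\|\Pi^+D(s_1)\|\le\tfrac14\|D(s_1)\|.
\end{equation}

\emph{Step 2: The linearized flow has dense range.} Let $(u_0,\varpi)\in\mathcal Z_M$ and $t_1=T-e^{-s_1}>0$. The flow of $\pa_tz=a\Delta z+F'(u)z$ from $0$ to $t_1$ is bounded on $L^2(\R^N)$. We show that its adjoint is injective, by the backward uniqueness argument of \cite{BT}.

After time reversal, the adjoint equation is $\pa_t\zeta=\bar a\Delta\zeta+V\zeta$, with $V$ a bounded matrix. For $t>0$, and as long as $\zeta\ne0$, the quotient $\Gamma=\|\nabla\zeta\|_{L^2}^2/\|\zeta\|_{L^2}^2$ satisfies
\[\tfrac12\Gamma'\|\zeta\|_{L^2}^2=-\|(\Delta+\Gamma)\zeta\|_{L^2}^2-\Re\int V\zeta\,\overline{(\Delta+\Gamma)\zeta}\le\tfrac14\|V\zeta\|_{L^2}^2.\]
So $\Gamma$ stays bounded. Since $\frac d{dt}\log\|\zeta\|_{L^2}\ge-\Gamma-C$, a nonzero solution cannot vanish in finite time.

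Thus the flow has dense range in $L^2(\R^N)$. It follows that the derivative $\mathcal D$ of $q[\cdot,\varpi](s_1)$ at $u_0$ maps $C_c^\infty$ onto a dense subspace of $\cH$. Approximating a basis of $\operatorname{Ran}\Pi^+$, we find a subspace $\Xi_\varpi\subset C_c^\infty$ of dimension $n_+$ on which $\mathcal D$ is injective and
\begin{equation}\label{transv}
\|\Pi^+\mathcal D\varphi\|\ge\tfrac34\|\mathcal D\varphi\|.
\end{equation}

\emph{Step 3: Counting dimensions.} Near $(u_0,\varpi)$, the map $(u_0',\varpi')\mapsto q[u_0',\varpi'](s_1)\in\cH$ is $C^1$ in $u_0'$, with derivative continuous in both variables. By parabolic regularity it is also Lipschitz in $\varpi'$. Let $(u_0',\varpi')$ and $(u_0'',\varpi'')$ be elements of $\mathcal Z_M$ close to $(u_0,\varpi)$, with $\varphi=u_0'-u_0''\in\Xi_\varpi$. The corresponding difference is
\[D(s_1)=\mathcal D\varphi+o(1)|\varphi|+O(|\varpi'-\varpi''|),\]
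where $|\cdot|$ is any norm on $\Xi_\varpi$ and $o(1)$ tends to $0$ with the size of the neighborhood. Comparing \eqref{cone} with \eqref{transv}, we obtain
\begin{equation}\label{lip}
|u_0'-u_0''|\le C|\varpi'-\varpi''|.
\end{equation}
This holds for $u_0',u_0''$ near $u_0$ and $\varpi',\varpi''$ in a closed ball $\mathcal B_\varpi$ centered at $\varpi$.

Now fix $u_0\in\mathcal S_M$. The set of $\varpi$ with $(u_0,\varpi)\in\mathcal Z_M$ is compact. Cover it by the interiors of finitely many balls $\mathcal B_{\varpi_l}$, and put $\Xi=\sum_l\Xi_{\varpi_l}$. Since $\mathcal Z_M$ is closed, every $(u_0+\varphi,\varpi')\in\mathcal Z_M$ with $\varphi\in\Xi$ small has $\varpi'\in\mathcal B_{\varpi_l}$ for some $l$.

For each $l$, these $\varphi$ form a closed subset of a small closed ball of $\Xi$. By \eqref{lip}, this subset meets each translate of $\Xi_{\varpi_l}$ in a Lipschitz image of a subset of $\R^{N+2}$. Since $n_+>N+2$, Fubini's theorem shows that it has measure zero in $\Xi$. Hence $u_0+\varphi\notin\mathcal S_M$ for almost every small $\varphi\in\Xi$. This proves Theorem \ref{T3}.\qed

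\section{Estimates on the approximate solutions}\label{S7}

\begin{proof}[Proof of Proposition \ref{Papp}]
Put $\psi_0=i\phi-\nu\log v$, $\psi=\psi_1+\dots+\psi_n$ and $\Psi=\psi_0+\psi$, so that $U_n=e^\Psi$. At fixed $x$ we have $\pa_t=-(p-1)\pa_v$. Hence
\begin{equation}\label{resid}
\begin{split}
\frac{v\,\cE(U_n)}{U_n}={}&-(p-1)(v\pa_v+B)\psi-c\big(e^{(p-1)\Re\psi}-1-(p-1)\Re\psi\big)\\
&-av\big(\Delta\Psi+\nabla\Psi\cdot\nabla\Psi\big)+\alpha v.
\end{split}
\end{equation}
Each space $\cA_l$ is stable under $\Re$, and $\cA_l\cA_m\subset\cA_{l+m}$. An $x$-derivative of a monomial adds one to its number of derivatives. It preserves the sum of the number of factors of $h$ and the power of $v$. Therefore, for all $l,m\ge0$,
\[v\Delta\psi_l\in\cA_{l+1},\qquad v\nabla\psi_l\cdot\nabla\psi_m\in\cA_{l+m+1},\qquad\alpha v\in\cA_1.\]
Expand the exponential in \eqref{resid} to order $n$. For $l\le n$, the terms in $\cA_l$ add up to
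\[-(p-1)(v\pa_v+B)\psi_l-R_l,\]
where $R_l\in\cA_l$ involves only $\psi_0,\dots,\psi_{l-1}$.

Let $g(x)$ be real and let $\mathcal P$ be a $\C$-valued polynomial. Then
\[(v\pa_v+B)\big(g\,v^j\mathcal P(\log v)\big)=g\,v^j\,\big(\mathcal P'+(j+B)\mathcal P\big)(\log v).\]
In the basis $(c,i)$ of $\C$, the matrix $B$ is $\operatorname{diag}(1,0)$. So $\mathcal P\mapsto\mathcal P'+(j+B)\mathcal P$ is onto, and a preimage can be chosen with degree larger by at most one. We can thus choose $\psi_l\in\cA_l$ inductively so that the terms in $\cA_l$ cancel. Since $R_1$ contains no logarithm, $\psi_1$ has degree at most one in $\log v$.

Under \eqref{sym}, the monomial \eqref{mono} is bounded by
\[Cv^{\,l-\vartheta\sum|\gamma_i|}\,v^{n-l}|\log v|^r\le Cv^{n\eta}|\log v|^r,\]
and a derivative costs at most a factor $Cv^{-\vartheta}$. This gives the first two estimates. What remains in \eqref{resid} is a finite sum of elements of the spaces $\cA_l$ with $l>n$, plus $O(|\psi|^{n+1})$. It is therefore $O(v^{n\eta})$, which is the third estimate.
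\end{proof}

\begin{proof}[Proof of Lemma \ref{Ljet}]
On the support of $W_{h,\phi}$ we have $|x|\le2\tau^{2/5}$. So $v\sim(p-1)\tau$, and \eqref{sym} holds with $\vartheta=\frac13$. By Proposition \ref{Papp}, $|W_{h,\phi}|\le2$ and $|R(W_{h,\phi})|\le C$, while $|R(W_{h,\phi})|\le Ce^{-Ks}$ for $|y|\le e^{s/10}$. The set $\{|y|\ge e^{s/10}\}$ has superexponentially small $\rho$-measure. This proves the bound on $\|R(W_{h,\phi})\|$, and allows us to ignore the cutoff below.

Put $\tilde h=e^sh(e^{-s/2}y)$, $\tilde\phi=\phi(e^{-s/2}y)$ and $\tilde v=p-1+\tilde h$. In similarity variables the monomial \eqref{mono} equals
\[(\alpha\tau)^j\prod\pa_y^{\gamma_i}\tilde h\ \prod\pa_y^{\gamma_i'}\tilde\phi\ \ \tilde v^{\,n-l}(\log\tilde v-s)^r.\]
Let $\mathbf j$ be the vector formed by $\alpha\tau$ and the derivatives of $\tilde h$ and $\tilde\phi$ of order between $0$ and $2n$. On the support,
\[|\mathbf j|\le Ce^{-s/2}(1+|y|)^3\le Ce^{-s/5}.\]
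The sum $\psi=\psi_1+\dots+\psi_n$ is a polynomial in $s$, whose coefficients are smooth functions of $\mathbf j$ vanishing at $\mathbf j=0$. Moreover
\[U_n/\Omega=(1+O(e^{-s}))\,e^{i\tilde\phi}\Big(1+\frac{\tilde h}{p-1}\Big)^{-\nu}e^\psi,\]
where the first factor does not depend on $(h,\phi)$. So $U_n/\Omega=1+O(s^C|\mathbf j|)$, which completes (i).

For (ii), let $h_*$ and $\phi_*$ be homogeneous of degrees $j$ and $j-2$. Adding them to $h$ and $\phi$ changes $\tilde h$ by $e^{\lambda_js}h_*(y)$ and $\tilde\phi$ by $e^{\lambda_js}\phi_*(y)$. By the mean value theorem in $\mathbf j$, the difference $D=W_{h+h_*,\phi+\phi_*}-W_{h,\phi}$ satisfies
\[\|D(s)-e^{\lambda_js}Y(s)\|\le Ce^{(\lambda_j-1/4)s},\qquad Y=-\frac\nu{p-1}h_*+i\phi_*+Y_1.\]
Here $Y_1$ is the linearization of $\psi$ at $\mathbf j=0$. It is a linear combination of derivatives of $h_*$ and $\phi_*$ of order at least $2$, with coefficients polynomial in $s$. Looking at the terms of highest degree in $y$, we see that the linear map $(h_*,\phi_*)\mapsto Y(0)$ is injective.

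By \eqref{step} and (i), $D(m+1)-\cK D(m)=o(e^{\lambda_jm})$. Hence $e^{\lambda_j}Y(m+1)-\cK Y(m)$ tends to $0$. Being a polynomial in $m$, it vanishes identically. Thus $\cK^mY(0)=e^{\lambda_jm}Y(m)$. Taking finite differences in $m$, we find that a power of $e^{-\lambda_j}\cK-1$ annihilates $Y(0)$, so $Y(0)\in E_j$. Since $\dim E_j=d_j+d_{j-2}$, the map $(h_*,\phi_*)\mapsto Y(0)$ is onto $E_j$. This proves (ii).
\end{proof}

\section{Estimates on the semigroup}\label{S8}

The kernel of $e^{ta\Delta}$ is $k_t(x)=(4\pi at)^{-N/2}e^{-|x|^2/(4at)}$. Its modulus is $|a|^{N/2}$ times the real heat kernel at time $|a|^2t$. Hence
\begin{equation}\label{Mehler}
e^{S\cL_0}f(y)=(k_{1-e^{-S}}*f)(e^{-S/2}y),\qquad|e^{S\cL_0}f|\le|a|^{N/2}\cM_S|f|.
\end{equation}
In particular $e^{S\cL_0}$ is a bounded semigroup on $\cH$. It is strongly continuous, because it is so on polynomials. The semigroup $e^{S\cL}$ is obtained from it by a bounded perturbation.

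\begin{proof}[Proof of Lemma \ref{Ldom}]
We have $|Bq+g|\le(|c|+\Lambda)|q|+f$. With $A=|a|^{N/2}(|c|+\Lambda)$, Duhamel's formula for $\cL_0$ and \eqref{Mehler} give
\[|q(s)|\le|a|^{N/2}\cM_{s-\sigma}|q(\sigma)|+\int_\sigma^s\cM_{s-s'}\big(A|q(s')|+|a|^{N/2}f(s')\big)ds'.\]
Iterating this inequality, and using the positivity and the semigroup property of $\cM$, we obtain \eqref{dom}. In particular $|e^{S\cL}f|\le C\cM_S|f|$ for $0\le S\le3$.

Duhamel's formula for $\cL$ and \eqref{dom} now bound the left side of \eqref{pert} by
\[C\int_0^S\big\|\cM_{S-t}\big(V(\sigma+t)\,\cM_t|q(\sigma)|\big)\big\|\,dt+C\sup\|f\|.\]
Put $r_1=1+e^{t-S}$ and $r_2=1+e^t$. By \eqref{Nel}, $\cM_t$ is a contraction from $L^2(\rho)$ to $L^{r_2}(\rho)$, and $\cM_{S-t}$ is a contraction from $L^{r_1}(\rho)$ to $L^2(\rho)$. Since $S\ge1$,
\[\frac1{r_1}-\frac1{r_2}=\frac{e^t(1-e^{-S})}{r_1r_2}\ge\frac{1-e^{-1}}4>\frac18.\]
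By H\"older's inequality, the integrand is at most $\|V(\sigma+t)\|_8\|q(\sigma)\|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lspec}]
The operator $\cM_1$ is Hilbert--Schmidt on $L^2(\rho)$, with a nonnegative kernel. Since $|\cK f|\le C\cM_1|f|$, the operator $\cK$ is Hilbert--Schmidt as well.

The operator $\cL$ preserves the polynomials of degree at most $m$. On them it is block triangular with respect to the degree, with diagonal block $B-\frac j2$ in degree $j$. That block has the eigenvalue $\lambda_j$ on $cy^\gamma$ and the eigenvalue $\lambda_{j+2}$ on $iy^\gamma$, where $|\gamma|=j$.

The Riesz projection of the complexification of $\cK$ at a nonzero eigenvalue has finite rank. Polynomials are dense in $\cH$, so the range of this projection is the image of the polynomials. That image is the generalized eigenspace of $\cK$ among polynomials. This determines the eigenvalues and the dimensions of the $E_j$. The descriptions of $E_0$, $E_1$ and $E_2$ follow by direct computation, using
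\[ac=(1-\beta\delta)c+i\beta(1+\delta^2).\]

Since $\Pi_2$ commutes with $\cL$ and $\cL E_2\subset i\R$, we have $\cQ\cL=0$. Finally, let $f$ have degree at most $2$. Then $f-\Pi_2f=\cL g$ for a polynomial $g$ of degree at most $2$. The quadratic part of $\cL g$ is $B-1$ applied to the quadratic part of $g$, and so it is purely imaginary. Hence $\Re f$ and $\Re\Pi_2f$ have the same quadratic part.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} I. S. Aranson and L. Kramer, The world of the complex Ginzburg--Landau equation, Rev. Mod. Phys. 74 (2002).
\bibitem{BT} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, Arch. Ration. Mech. Anal. 50 (1973).
\bibitem{BK} J. Bricmont and A. Kupiainen, Universality in blow-up for nonlinear heat equations, Nonlinearity 7 (1994).
\bibitem{CDW} T. Cazenave, F. Dickstein and F. B. Weissler, Finite-time blowup for a complex Ginzburg--Landau equation, SIAM J. Math. Anal. 45 (2013).
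\bibitem{CHM} T. Cazenave, Z. Han and Y. Martel, Blowup on an arbitrary compact set for a Schr\"odinger equation with nonlinear source term, arXiv:1906.02983.
\bibitem{CMZ} T. Cazenave, Y. Martel and L. Zhao, Solutions blowing up on any given compact set for the energy subcritical wave equation, arXiv:1812.03949.
\bibitem{CHNW} J. Chen, T. Y. Hou, V. T. Nguyen and Y. Wang, On the stability of blowup solutions to the complex Ginzburg--Landau equation in $\R^d$, arXiv:2407.15812.
\bibitem{DF} J. Dahne and J.-L. Figueras, Self-similar singular solutions to the nonlinear Schr\"odinger and the complex Ginzburg--Landau equations, arXiv:2410.05480.
\bibitem{DNZc} G. K. Duong, N. Nouaili and H. Zaag, Construction of blowup solutions for the complex Ginzburg--Landau equation with critical parameters, Mem. Amer. Math. Soc. (2023), arXiv:1912.05922.
\bibitem{DNZ} G. K. Duong, N. Nouaili and H. Zaag, Flat blow-up solutions for the complex Ginzburg Landau equation, Arch. Ration. Mech. Anal. (2024), arXiv:2308.02297.
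\bibitem{FK} S. Filippas and R. V. Kohn, Refined asymptotics for the blowup of $u_t-\Delta u=u^p$, Comm. Pure Appl. Math. 45 (1992).
\bibitem{HV1} M. A. Herrero and J. J. L. Vel\'azquez, Blow-up behaviour of one-dimensional semilinear parabolic equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993).
\bibitem{HV2} M. A. Herrero and J. J. L. Vel\'azquez, Generic behaviour of one-dimensional blow up patterns, Ann. Scuola Norm. Sup. Pisa 19 (1992).
\bibitem{KL} S. Kichenassamy and W. Littman, Blow-up surfaces for nonlinear wave equations I, Comm. Partial Differential Equations 18 (1993).
\bibitem{MaZ} N. Masmoudi and H. Zaag, Blow-up profile for the complex Ginzburg--Landau equation, J. Funct. Anal. 255 (2008).
\bibitem{MZ98} F. Merle and H. Zaag, Optimal estimates for blowup rate and behavior for nonlinear heat equations, Comm. Pure Appl. Math. 51 (1998).
\bibitem{MZ} F. Merle and H. Zaag, On degenerate blow-up profiles for the subcritical semilinear heat equation, arXiv:2205.06795.
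\bibitem{N} E. Nelson, The free Markoff field, J. Funct. Anal. 12 (1973).
\bibitem{NZ} N. Nouaili and H. Zaag, Construction of a blow-up solution for the complex Ginzburg--Landau equation in some critical case, arXiv:1703.00081.
\bibitem{PS} P. Plech\'a\v c and V. \v Sver\'ak, On self-similar singular solutions of the complex Ginzburg--Landau equation, Comm. Pure Appl. Math. 54 (2001).
\bibitem{P} S. Popp, O. Stiller, E. Kuznetsov and L. Kramer, The cubic complex Ginzburg--Landau equation for a backward bifurcation, Phys. D 114 (1998).
\bibitem{V2} J. J. L. Vel\'azquez, Higher-dimensional blow up for semilinear parabolic equations, Comm. Partial Differential Equations 17 (1992).
\bibitem{V1} J. J. L. Vel\'azquez, Classification of singularities for blowing up solutions in higher dimensions, Trans. Amer. Math. Soc. 338 (1993).
\bibitem{Z} H. Zaag, Blow-up results for vector-valued nonlinear heat equations with no gradient structure, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 15 (1998).
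\end{thebibliography}

\end{document}
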